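\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\KK{\mathbb{K}}
\def\Qb{\overline{\mathbb{Q}}}
\def\kk{\mathbf{k}}
\def\D{\mathcal{D}}
\def\h{\mathcal{H}}
\def\surf{\mathbf{S}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Cone{\operatorname{Cone}}
\def\Br{\operatorname{Br}}
\def\Stab{\operatorname{Stab}}
\def\per{\operatorname{per}}
\def\thick{\operatorname{thick}}
\def\Gal{\operatorname{Gal}(\Qb/\QQ)}

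\title[Unreachable spherical twists]{Unreachable spherical twists: disconnected stability spaces of quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of stability conditions on the 3-Calabi-Yau category of a marked surface need not be connected: for the once-punctured torus it has infinitely many components. For general quivers this behaviour is the rule. For almost every quiver, endowed with a generic potential, the absolute Galois group of $\QQ$ acts faithfully on the set of components, and the group of auto-equivalences is not generated by the stabilizer of the principal component together with finitely many elements. The main construction is a single quiver with an integral potential which has a spherical module for every algebraic number.

\vskip .3cm
{\parindent=0pt \it Key words:} Stability condition, spherical twist, quiver with potential, marked surface, absolute Galois group
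\end{abstract}

\maketitle

\section{Introduction}

A quiver with potential $(Q,W)$ defines a 3-Calabi-Yau category $\D$, the finite dimensional derived category of its Ginzburg algebra $\Gamma$. Cluster theory describes the part of $\D$ which can be reached from the standard heart by tilting. This part singles out a component $\Stab^\circ\D$ of Bridgeland's space of stability conditions $\Stab\D$, whose stabilizer $\Aut^\circ\D$ contains the Seidel-Thomas braid group $\Br\Gamma$.

For the quiver with potential of a marked surface, much is known about the reachable part. Br\"ustle and Qiu \cite{BQ} relate the automorphisms of the cluster category to tagged mapping classes and compare $\Br\Gamma$ with the shifts. Bridgeland and Smith \cite{BS} describe $\Stab^\circ\D$ by quadratic differentials. In the unpunctured case this component is simply connected \cite{KQ}, although not always contractible \cite{CHQY}.

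These results leave open whether the reachable part is everything. Is $\Stab\D$ connected? Is every spherical twist contained in $\Br\Gamma$? For Dynkin quivers the whole space $\Stab\D$ is contractible \cite{QW,AMY}, while for surfaces connectedness is recorded as unknown in \cite{KSW}. The purpose of this paper is to answer both questions in the negative and to show how large the failure can be.

The first counterexample is a marked surface. We prove in Theorem~\ref{thm:torus} that for the once-punctured torus, with Labardini-Fragoso's potential, $\Stab\D$ has infinitely many components. Moreover, $\Br\Gamma$ is a non-normal subgroup of infinite index in the group generated by all spherical twists, although this larger group still acts trivially on the cluster category. There are non-degenerate Jacobi-finite counterexamples in every rank $n\geq3$ (Corollary~\ref{cor:markov}).

Our main result concerns general quivers. We construct a quiver $Q^u$ without multiple arrows and a potential $W^u$ with integer coefficients, which admit a spherical module $M_\lambda$ for every $\lambda\in\Qb$. The Galois group permutes these modules as it permutes the numbers $\lambda$. We deduce in Theorem~\ref{thm:universal} that
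\[
\Gal\ \text{ acts faithfully on }\ \pi_0(\Stab\D),
\]
and that $\Aut\D$ cannot be generated by $\Aut^\circ\D$ and a finite set. Theorem~\ref{thm:generic} shows that both statements persist for a generic potential on any quiver containing $Q^u$. They therefore hold for \emph{almost every quiver}: among the quivers on $n$ vertices with bounded arrow multiplicities, the proportion of exceptions tends to zero as $n\to\infty$.

The closest earlier work is due to Nordskova \cite{N}, who found the first smooth projective varieties with disconnected stability space; see also \cite{OY}. We take from \cite{N} the principle that a numerically trivial symmetry with a fixed point in a component fixes that component pointwise, and the idea of applying it to field automorphisms, whose action was studied by Sosna \cite{So}. A similar principle for exceptional collections appears in \cite{CHS}. Nordskova's criterion needs two completely orthogonal spherical objects. We remove this hypothesis (Theorem~\ref{thm:criterion}), and we give an argument for infinite generation based on the orders of symmetries. The essential new ingredient is the universal family $M_\lambda$. It is in the spirit of Murphy's law \cite{V}, but here the quiver is fixed, the modules have to be rigid, and their equations have to be transversal. We achieve this by storing the coefficients of a polynomial in diagonal matrices which are isolated solutions of one fixed system of equations.

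We do not decide whether $\Stab\D$ is connected for surfaces with non-empty boundary, and no Jacobi-finiteness is claimed for the universal examples.

\section{Preliminaries}

\subsection{Ginzburg algebra and spherical twists}
Throughout, $\kk$ is an algebraically closed field of characteristic zero, quivers are finite, and paths are composed from right to left. Let $Q$ be a quiver without loops or 2-cycles and $W$ a potential on $Q$, that is, a possibly infinite linear combination of cycles up to rotation. We write $\Gamma$ for the complete Ginzburg dg algebra and $\D=\D(Q,W)$ for its finite dimensional derived category.

We use the following facts from \cite{K,KY}. The category $\D$ is 3-Calabi-Yau. It has a bounded t-structure $(\D^{\leq0},\D^{\geq0})$ whose heart $\h$ consists of the finite dimensional nilpotent representations of $Q$ on which all cyclic derivatives $\partial_aW$ vanish. We call the objects of $\h$ \emph{modules}. The simple modules $S_i$, one for each vertex, give a basis of the Grothendieck group $K(\D)$. If $(Q,W)$ is Jacobi-finite, its cluster category is $\mathcal{C}=\per\Gamma/\D$, see \cite{A}.

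An object $E\in\D$ is \emph{spherical} if $\Hom^\bullet(E,E)=\kk\oplus\kk[-3]$. By the Calabi-Yau property, a module $M$ is spherical if and only if $\End M=\kk$ and $\Ext^1(M,M)=0$. The twist $\phi_E$ is the auto-equivalence \cite{ST} whose inverse is given by the triangle
\begin{equation}\label{eq:twist}
\Hom^\bullet(E,X)\otimes E\longrightarrow X\longrightarrow\phi_E^{-1}X\longrightarrow .
\end{equation}
In particular $\phi_E^{-1}E=E[-2]$. The \emph{Seidel-Thomas braid group} $\Br\Gamma$ is generated by the twists $\phi_{S_i}$. Formula \eqref{eq:twist} makes sense for $X\in\per\Gamma$, and its first term still lies in $\D$. Hence every spherical twist induces the identity on $\mathcal{C}$.

\subsection{The principal component}
Let $\Stab\D$ be the space of stability conditions on $\D$ with the support property with respect to $K(\D)$. It is Hausdorff, and the central charge map
\[
\mathcal{Z}\colon\Stab\D\to\Hom(K(\D),\CC)
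\]
is a local homeomorphism \cite{B}. The definition only involves the triangulated structure. So every exact auto-equivalence, $\kk$-linear or not, acts on $\Stab\D$ by a homeomorphism.

A heart is \emph{finite} if it is a length category with finitely many simples. The stability conditions with a given finite heart form a non-empty connected set, and two finite hearts related by a simple tilt determine the same component, see \cite[\S7]{BS}. The component determined by $\h$ is the \emph{principal component} $\Stab^\circ\D$. We denote by $\Aut\D$ the group of $\kk$-linear exact auto-equivalences and by $\Aut^\circ\D$ the stabilizer of $\Stab^\circ\D$. Since $\phi_{S_i}\h$ arises from $\h$ by two simple tilts, we have $\Br\Gamma\subset\Aut^\circ\D$.

\section{Unreachable spherical objects}

\subsection{Symmetries}

\begin{definition}
A \emph{symmetry} of $\D$ is an exact auto-equivalence $\Psi$, not necessarily $\kk$-linear, such that $\Psi S_i\cong S_i$ for all $i$.
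\end{definition}

A symmetry preserves $\h$ and acts trivially on $K(\D)$.

\begin{example}\label{ex:symmetry}
A permutation of parallel arrows which preserves $W$ is an automorphism of $\Gamma$ and induces a symmetry. Likewise, an automorphism $\alpha$ of the field $\kk$ which fixes the coefficients of $W$ is an automorphism of the dg ring $\Gamma$. It induces a symmetry $\alpha_*$, which applies $\alpha$ to the matrix entries of a module. By \eqref{eq:twist} we have $\alpha_*(\phi_EX)\cong\phi_{\alpha_*E}(\alpha_*X)$.
\end{example}

The next lemma is the observation of \cite[Lemma~2.1(1)]{N}.

\begin{lemma}\label{lem:fixed}
An exact auto-equivalence is a symmetry if and only if it fixes $\Stab^\circ\D$ pointwise. In particular, $\Aut^\circ\D$ normalizes the group of symmetries.
\end{lemma}

\begin{proof}
The fixed locus of a symmetry $\Psi$ is closed. It is open because $\mathcal{Z}\circ\Psi=\mathcal{Z}$ and $\mathcal{Z}$ is locally injective. It contains the stability conditions with heart $\h$, hence all of $\Stab^\circ\D$. Conversely, an auto-equivalence fixing all stability conditions with heart $\h$ permutes the simples of $\h$ and fixes their classes.
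\end{proof}

\begin{theorem}\label{thm:criterion}
Let $E$ be a spherical object with cohomology in degrees $-c,\dots,c$, and let $\Psi$ be a symmetry.
\begin{enumerate}
\item If $\Psi$ preserves the heart $\phi_E^n\h$ for some $n>c$, then $\Psi E\cong E$.
\item If $\Psi E\not\cong E$, then the components $\phi_E^n\Stab^\circ\D$, $n\in\ZZ$, are pairwise distinct.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Put $E'=\Psi E$. This object is spherical and has non-zero cohomology in the same degrees as $E$. As $\phi_E^{-n}E=E[-2n]$, the object $E$ lies in $\phi_E^n\D^{\geq2n-c}$. This subcategory is preserved by $\Psi$, so
\[
\phi_E^{-n}E'\in\D^{\geq2n-c}.
\]
Since $E'\in\D^{\leq c}$ and $2n-c>c$, every morphism $E'\to\phi_E^{-n}E'$ vanishes. On the other hand, iterating \eqref{eq:twist} gives such a morphism whose cone lies in the thick subcategory $\thick(E)$. Thus $E'[1]$ is a summand of this cone, and $E'\in\thick(E)$.

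The category $\thick(E)$ has a bounded t-structure with semisimple heart $\operatorname{add}E$, cf.\ \cite{KYZ}. Let $p\leq q$ be the extreme degrees in which $E'$ has cohomology for this t-structure, and let $H^p,H^q\in\operatorname{add}E$ be the corresponding cohomology objects. Any non-zero map $H^q\to H^p$ yields a composition
\[
E'\longrightarrow H^q[-q]\longrightarrow H^p[-q]\longrightarrow E'[p-q]
\]
which is non-zero on the $q$-th cohomology. Since $E'$ is spherical, we get $p=q$ and $E'\cong E[-p]$. Comparing degrees in the standard t-structure gives $p=0$.

(2) Otherwise $\phi_E^n\in\Aut^\circ\D$ for some $n\neq0$, and after passing to a multiple we may assume $n>c$. Then $\phi_E^n\h$ is the heart of a point of $\Stab^\circ\D$. It is preserved by $\Psi$ by Lemma~\ref{lem:fixed}, contradicting (1).
\end{proof}

We also need to know that symmetries cannot move a rigid object too much. The proof is the usual open orbit argument.

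\begin{lemma}\label{lem:finite}
If $E\in\D$ satisfies $\Hom(E,E[1])=0$, then the objects $\Psi E$, where $\Psi$ runs over all symmetries, form finitely many isomorphism classes.
\end{lemma}

\begin{proof}
Write $E$ as an iterated extension of a sequence $X_1,\dots,X_r$ of shifted simple modules. Each $\Psi E$ is a rigid iterated extension of the same sequence. Put $S=\bigoplus S_i$ and endow the finite dimensional algebra $\Hom^\bullet(S,S)$ with its minimal $A_\infty$-structure. The iterated extensions of $X_1,\dots,X_r$ are the one-sided twisted complexes $E_x$ on $\bigoplus X_j$, where $x$ runs over the affine variety $\mathcal{X}$ of solutions of the Maurer-Cartan equation.

Suppose that $E_x$ is rigid. The spaces $\Hom^\bullet(E_x,E_y)$, $y\in\mathcal{X}$, are computed by the fibres of a bounded complex of free $\mathcal{O}_{\mathcal{X}}$-modules of finite rank. The fibre at $x$ has no cohomology in degree $1$. Hence the identity of $E_x$ extends to a family of morphisms $g_y\colon E_x\to E_y$ for $y$ near $x$. The morphism $g_y$ is invertible if and only if $\Hom^\bullet(S,\Cone g_y)=0$, which is an open condition. So every rigid isomorphism class is an open subset of $\mathcal{X}$. A noetherian space contains only finitely many pairwise disjoint non-empty open subsets.
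\end{proof}

\subsection{Spherical modules from relations}
A \emph{presentation} $(F,R)$ consists of a quiver $F$, in which loops and cycles are allowed, and a finite list $R$ of relations. A relation $r$ is a finite linear combination of paths, possibly trivial, from a vertex $s(r)$ to a vertex $t(r)$. Its Tits form is
\[
q(d)=\sum_{i}d_i^2-\sum_{a}d_{s(a)}d_{t(a)}+\sum_{r\in R}d_{s(r)}d_{t(r)},
\]
where $i$ and $a$ run over the vertices and the arrows of $F$.

\begin{definition}
A finite dimensional representation $M$ of $(F,R)$ over a field is \emph{exceptional} if its endomorphisms are scalars, its first order deformations are trivial, and $q(\underline{\dim}\,M)=1$.
\end{definition}

Let $d=\underline{\dim}\,M$, and let $\rho$ be the polynomial map which evaluates the relations on representations of $F$ of dimension $d$. First order deformations of $M$ are the elements of $\ker\mathrm{d}_M\rho$. If the endomorphisms of $M$ are scalars, the trivial ones form a subspace of dimension $\sum d_i^2-1$. If moreover $q(d)=1$, counting dimensions gives
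\begin{equation}\label{eq:transversal}
M\text{ is exceptional}\iff\mathrm{d}_M\rho\text{ is surjective}.
\end{equation}

Now let $(Q,W)$ be a quiver with potential. Suppose that the arrows of a full subquiver of $Q$ are divided into an acyclic quiver $F$ and a remaining set $C$. For $c\in C$, let $r_c$ be the part of $\partial_cW$ formed by the paths in $F$.

\begin{lemma}\label{lem:spherical}
An exceptional representation $M$ of $(F,(r_c)_{c\in C})$, extended by zero to $Q$, is a spherical module of $(Q,W)$.
\end{lemma}

\begin{proof}
The representation is nilpotent since $F$ is acyclic. For the same reason, if $a$ is an arrow of $F$, then every path in $\partial_aW$ contains an arrow outside $F$ and acts as zero. For $c\in C$, the element $\partial_cW$ acts as $r_c$, hence as zero. All other arrows have an endpoint outside the support of $M$. So $M$ is a module, and $\End M=\kk$.

A first order deformation of this module is a pair $(\xi,\eta)$, where $\xi$ deforms the arrows of $F$ and $\eta$ those of $C$. The part of the function $\operatorname{tr}W$ which is linear in $C$ is $\sum_c\operatorname{tr}(c\,r_c)$. Therefore the linearized equations $\partial_aW=0$, for $a$ in $F$, say that $\eta$ is annihilated by the transpose of $\mathrm{d}_M\rho$. By \eqref{eq:transversal} we obtain $\eta=0$. The equations $\partial_cW=0$ now say that $\xi$ is a deformation of $M$ as a representation of $(F,(r_c))$, so it is trivial. Thus $\Ext^1(M,M)=0$.
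\end{proof}

Conversely, let $(F,R)$ be a presentation with $F$ acyclic whose relations involve only paths of length at least two. As in \cite{K}, its \emph{associated quiver with potential} is obtained by adding an arrow $c_r\colon t(r)\to s(r)$ for each relation and setting $W=\sum_rc_rr$. In the cases we use, this creates no 2-cycles. By Lemma~\ref{lem:spherical}, exceptional representations of $(F,R)$ are spherical modules.

\subsection{A universal presentation}
Consider the quiver with two vertices $\bullet$ and $\infty$ and nine arrows: loops $D,L,P,Y$ at $\bullet$, arrows $v,z\colon\infty\to\bullet$ and $w\colon\bullet\to\infty$, and loops $m,t$ at $\infty$. We impose eight relations:
\begin{align}
&DL=4LD, && Dv=v, \label{eq:r1}\\
&DP-PD+P^2=P, && DY-YD+Y^2=1, \label{eq:r2}\\
&w(1-L)D=mw(1-L), && wv=1, \label{eq:r3}\\
&z=v+L(1-P)z+LPzt, && wYz=0. \label{eq:r4}
\end{align}
The first line will produce an ordered basis, and the second line will allow two arbitrary binary words to be written along it. The last two lines evaluate the polynomial encoded by these words.

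Let $\lambda\in\Qb$ and let $f\in\ZZ[t]$ be an irreducible polynomial with root $\lambda$. We write
\begin{equation}\label{eq:f}
f(t)=\sum_{j=0}^{N-1}y_j\,t^{n_j},\qquad y_j=\pm1,\quad n_0=0,\quad p_j:=n_{j+1}-n_j\in\{0,1\}.
\end{equation}
To do so, express each coefficient of $f$ as a non-empty sum of signs, using $0=1-1$ where needed. We put $p_{N-1}=0$, and we make the same choices for all conjugates of $\lambda$.

Define a representation $U_\lambda$ over $\QQ(\lambda)$ as follows. It has a line at $\infty$ and a space with basis $e_0,\dots,e_{N-1}$ at $\bullet$. With the convention $e_N=0$, the arrows act by
\begin{gather*}
De_j=4^je_j,\qquad Le_j=e_{j+1},\qquad Pe_j=p_je_j,\qquad Ye_j=y_je_j,\\
v=e_0,\qquad z=\sum_j\lambda^{n_j}e_j,\qquad w(e_j)=1\ \ (j<N),\qquad m=4^{N-1},\qquad t=\lambda.
\end{gather*}

\begin{lemma}\label{lem:universal}
The representation $U_\lambda$ satisfies \eqref{eq:r1}--\eqref{eq:r4} and is exceptional.
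\end{lemma}

\begin{proof}
The relations are checked directly, noting that $w(1-L)$ is the last coordinate function $e_{N-1}^*$ and that $wYz=f(\lambda)$. The line at $\infty$ generates $U_\lambda$, so all endomorphisms are scalars. The Tits form takes the value
\[
(N^2+1)-(4N^2+3N+2)+(3N^2+3N+2)=1.
\]

Consider a deformation over the dual numbers, and denote its maps by the same letters. The vectors $v,Lv,\dots,L^{N-1}v$ form a basis, so up to isomorphism we may assume $L^jv=e_j$ for $j<N$. By \eqref{eq:r1} we have $DL^jv=4^jL^jv$ for all $j$. Thus $D$ is undeformed. As $D-4^N$ is invertible, we also get $L^Nv=0$, so $L$ is undeformed.

If $(\xi_{ij})$ and $(\zeta_{ij})$ are the first order terms of $P$ and $Y$, then \eqref{eq:r2} reads
\[
(4^i-4^j+p_i+p_j-1)\,\xi_{ij}=0,\qquad (4^i-4^j+y_i+y_j)\,\zeta_{ij}=0.
\]
For $i=j$ the coefficients are $\pm1$ and $\pm2$. For $i\neq j$ they are non-zero because $|4^i-4^j|\geq3$. Hence $P$ and $Y$ are undeformed.

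By \eqref{eq:r3}, the covector $w(1-L)$ is a left eigenvector of $D$ which reduces to $e_{N-1}^*$. The eigenvalues of $D$ are distinct, so $m=4^{N-1}$ and $w(1-L)$ is a multiple of $e^*_{N-1}$. Thus $w$ takes the same value on all basis vectors, and this value is $wv=1$.

Finally, the first relation in \eqref{eq:r4} gives $z_0=1$ and $z_{j+1}=t^{p_j}z_j$ for the coordinates of $z$, that is, $z_j=t^{n_j}$. The second one then becomes $f(t)=0$. Since $\lambda$ is a simple root of $f$, both $t$ and $z$ are undeformed.
\end{proof}

It remains to remove the cycles. We use a standard device from the theory of universal localization, cf.\ \cite{NRS}.

\begin{theorem}\label{thm:family}
There is a quiver $Q^u$ without loops, 2-cycles or multiple arrows, and a finite potential $W^u$ on $Q^u$ with integer coefficients, which over $\Qb$ admit pairwise non-isomorphic spherical modules $M_\lambda$, $\lambda\in\Qb$, such that
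\[
\alpha_*M_\lambda\cong M_{\alpha(\lambda)}\qquad\text{for all }\alpha\in\Gal.
\]
\end{theorem}

\begin{proof}
We modify the above presentation in two steps. All its relations involve paths of length at most four.

First, replace each vertex $i$ by five vertices $(i,0),\dots,(i,4)$, joined by auxiliary arrows $h\colon(i,l-1)\to(i,l)$. Replace each arrow $a\colon i\to j$ by four arrows $a_l\colon(i,l-1)\to(j,l)$, subject to the three relations $ha_l=a_{l+1}h$. Turn each original relation from $i$ to $j$ into a relation from $(i,0)$ to $(j,4)$ by padding its paths with arrows $h$ to length four.

Second, subdivide every arrow by a new vertex, and declare its first half auxiliary. The second half is auxiliary if the arrow was. For every relation $r$, add a new vertex $k_r$ and an auxiliary arrow $h_r\colon t(r)\to k_r$, and replace $r$ by $h_rr$.

The result is a presentation $(F^u,R^u)$ with $F^u$ acyclic. Its auxiliary arrows form two trees which together contain all vertices. If these arrows act invertibly, a change of bases makes them identities, and then the four copies of each original arrow agree. Hence the representations of $(F^u,R^u)$ with invertible auxiliary arrows are equivalent to the representations of the original presentation, both over a field and over the dual numbers. Corresponding representations have the same Tits form, because every additional vertex is compensated by an auxiliary arrow and every additional copy of an arrow by a relation. So $U_\lambda$ gives an exceptional representation $M_\lambda$ of $(F^u,R^u)$ over $\QQ(\lambda)$.

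Let $(Q^u,W^u)$ be the associated quiver with potential. By the second step, it has no loops, 2-cycles or multiple arrows. The modules $M_\lambda$ are spherical by Lemma~\ref{lem:spherical}, and $\alpha_*M_\lambda=M_{\alpha(\lambda)}$ by construction. The spaces at $(\infty,0)$ and $(\infty,1)$ are lines, and the ratio
\begin{equation}\label{eq:tau}
\tau=t_1/h
\end{equation}
of the two indicated paths between them is an isomorphism invariant. It takes the value $\lambda$ on $M_\lambda$.
\end{proof}

\section{Applications}

\subsection{The once-punctured torus}
Let $\surf$ be the torus with one puncture and empty boundary. A triangulation of $\surf$ has three arcs and two triangles. Its quiver is the \emph{Markov quiver}, with arrows
\[
a_1,a_2\colon1\to2,\qquad b_1,b_2\colon2\to3,\qquad c_1,c_2\colon3\to1,
\]
and its potential is
\[
W=c_1b_1a_1+c_2b_2a_2+x\,c_2b_1a_2c_1b_2a_1,\qquad x\in\kk^*.
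\]
This potential is non-degenerate \cite{LF} and Jacobi-finite \cite{L}. We write $\D(\surf)$ and $\Br\surf$ for the corresponding category and braid group.

\begin{theorem}\label{thm:torus}
Let $\surf$ be the once-punctured torus.
\begin{enumerate}
\item The space $\Stab\D(\surf)$ and the exchange graph of all finite hearts in $\D(\surf)$ have infinitely many connected components.
\item In the group generated by all spherical twists, which acts trivially on the cluster category, the subgroup $\Br\surf$ has infinite index and is not normal.
\end{enumerate}
\end{theorem}

\begin{proof}
The elliptic involution of $\surf$ preserves the three arcs and exchanges the two triangles. On the quiver it exchanges the indices $1$ and $2$ of the arrows. This rotates the cycle of length six, so it preserves $W$ and defines a symmetry $\iota$.

Let $F$ consist of the arrows $a_i$ and $b_i$. The relations $r_{c_i}$ are $b_1a_1$ and $b_2a_2$. Let $A$ be the representation of dimension $(1,1,1)$ with
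\[
a_1=b_2=1,\qquad a_2=b_1=0.
\]
(It is Bondal's exceptional module, which was used for another purpose in \cite{Ku}.) Its endomorphisms are scalars and its Tits form is $3-4+2=1$. The differential of $(b_1a_1,b_2a_2)$ at $A$ is $(\mathrm{d}b_1,\mathrm{d}a_2)$, which is surjective. So $A$ is a spherical module by \eqref{eq:transversal} and Lemma~\ref{lem:spherical}.

The arrow $a_1$ acts as zero on $\iota A$, hence $\iota A\not\cong A$. By Theorem~\ref{thm:criterion}, the finite hearts $\phi_A^n\h$ determine pairwise distinct components of $\Stab\D(\surf)$. In particular, no two of them are joined by simple tilts through finite hearts. This proves (1). It also shows that no non-trivial power of $\phi_A$ lies in $\Br\surf$, so the index is infinite.

Consider now the spherical object $E=\phi_A^{-1}S_1$. By \eqref{eq:twist}, its cohomology in degree $-1$ is the kernel of the surjection $A\to S_1$. On this kernel $b_1$ acts as zero and $b_2$ does not. Thus $\iota E\not\cong E$, and Theorem~\ref{thm:criterion} shows that $\phi_E=\phi_A^{-1}\phi_{S_1}\phi_A$ does not preserve the principal component. So this conjugate of $\phi_{S_1}$ is not in $\Br\surf$.
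\end{proof}

\subsection{Galois action and infinite generation}
We isolate the property provided by Theorem~\ref{thm:family}, since it will be needed over a larger field as well.

\begin{definition}
A quiver with potential over $\kk$ is \emph{Galois universal} if there are an action of $\Gal$ on $\kk$ by field automorphisms fixing the coefficients of the potential, and pairwise non-isomorphic spherical modules $M_\lambda$, $\lambda\in\Qb$, with $\alpha_*M_\lambda\cong M_{\alpha(\lambda)}$.
\end{definition}

\begin{lemma}\label{lem:hilbert}
For every $\alpha\neq1$ in $\Gal$ there is $\lambda\in\Qb$ with $\alpha(\lambda)\notin\QQ(\lambda)$.
\end{lemma}

\begin{proof}
Choose $\nu$ with $\nu'=\alpha(\nu)\neq\nu$, and put $K=\QQ(\nu,\nu')$. By Hilbert's irreducibility theorem, in the form with rational specializations \cite[Chapters~12 and~13]{FJ}, there is $r\in\QQ$ such that neither $\nu'+r$ nor $(\nu+r)(\nu'+r)$ is a square in $K$. Let $\lambda$ be a square root of $\nu+r$. Then $\nu'+r=\alpha(\lambda)^2$ is not a square in $K(\lambda)$.
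\end{proof}

\begin{theorem}\label{thm:universal}
Let $(Q,W)$ be Galois universal, for instance $(Q^u,W^u)$ over $\Qb$.
\begin{enumerate}
\item The group $\Gal$ acts faithfully on the set of connected components of $\Stab\D$.
\item A group generated by $\Aut^\circ\D$ and finitely many elements of $\Aut\D$ never contains all spherical twists. In particular, it is a proper subgroup of $\Aut\D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\phi_\lambda$ for the twist of $M_\lambda$ and $\Sigma_\lambda=\phi_\lambda\Stab^\circ\D$ for the component determined by $\phi_\lambda\h$. By Example~\ref{ex:symmetry} we have $\alpha_*\Sigma_\lambda=\Sigma_{\alpha(\lambda)}$. We claim that
\begin{equation}\label{eq:pointwise}
\alpha_*\text{ fixes }\Sigma_\lambda\text{ pointwise}\iff\alpha(\lambda)=\lambda.
\end{equation}
If $\alpha(\lambda)=\lambda$, then $\phi_\lambda^{-1}\alpha_*\phi_\lambda$ is a symmetry and Lemma~\ref{lem:fixed} applies. Conversely, if $\alpha_*$ fixes $\Sigma_\lambda$ pointwise, it preserves $\phi_\lambda\h$. Theorem~\ref{thm:criterion}(1) with $c=0$ and $n=1$ then gives $M_{\alpha(\lambda)}\cong M_\lambda$.

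(1) By \eqref{eq:pointwise} and Galois theory, the component $\Sigma_\lambda$ determines the subfield $\QQ(\lambda)$ of $\Qb$. Given $\alpha\neq1$, take $\lambda$ as in Lemma~\ref{lem:hilbert}. Then $\QQ(\alpha(\lambda))\neq\QQ(\lambda)$, and so $\alpha_*\Sigma_\lambda\neq\Sigma_\lambda$.

(2) Let $G$ be generated by $\Aut^\circ\D$ and $\Phi_1,\dots,\Phi_r$. The objects $\Phi_j^{\pm1}S_i$ are rigid. By Lemma~\ref{lem:finite}, there is an integer $b$ such that each of them has an orbit of size at most $b$ under the group of symmetries.

Call $\Phi\in\Aut\D$ \emph{$b$-small} if for every symmetry $\Psi$ there is an integer $e\geq1$, with no prime factor larger than $b$, such that $\Phi^{-1}\Psi^e\Phi$ is a symmetry. The elements of $\Aut^\circ\D$ are $b$-small by Lemma~\ref{lem:fixed}, with $e=1$. The elements $\Phi_j^{\pm1}$ are $b$-small, with $e=b!$. A product $\Phi\Phi'$ of $b$-small elements is $b$-small: if $\Psi'=\Phi^{-1}\Psi^e\Phi$ and $\Phi'^{-1}\Psi'^{\,e'}\Phi'$ are symmetries, then the exponent $ee'$ works for $\Phi\Phi'$. Hence all elements of $G$ are $b$-small.

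Now choose a prime $\ell>b$, a generator $\lambda$ of a cyclic extension of $\QQ$ of degree $\ell$, and $\alpha\in\Gal$ which restricts to a generator of its Galois group. By Lemma~\ref{lem:fixed} and \eqref{eq:pointwise}, the functor $\phi_\lambda^{-1}\alpha_*^e\phi_\lambda$ is a symmetry only if $\ell$ divides $e$. So $\phi_\lambda$ is not $b$-small, and $\phi_\lambda\notin G$.
\end{proof}

\subsection{Generic potentials}
In this subsection $\kk=\CC$. We call a potential \emph{generic} if its coefficients, one for each cycle up to rotation, are algebraically independent over $\QQ$. The generic potentials form the complement of countably many hypersurfaces. Outside a further countable union of hypersurfaces they are non-degenerate \cite[Corollary~7.4]{DWZ}, so they include the very general potentials used to categorify cluster algebras.

Let $\KK=\bigcup_n\Qb((\varepsilon^{1/n}))$ be the field of Puiseux series over $\Qb$. It is algebraically closed of the cardinality of $\CC$, and $\Gal$ acts on it through the coefficients.

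\begin{lemma}\label{lem:lift}
Let $(Q',W')$ be associated to a presentation $(F,R)$ with integer coefficients, and let $W$ be a generic potential on a quiver $Q$ containing $Q'$ as a full subquiver. There is a field isomorphism $\CC\cong\KK$ with the following properties.
\begin{enumerate}
\item The coefficients of $W$ lie in $\QQ[[\varepsilon]]$, and $W\equiv W'$ modulo $\varepsilon$.
\item Every exceptional representation $M$ of $(F,R)$ over a number field $K$ is the reduction of a representation $\widetilde M$ over $K[[\varepsilon]]$ which defines a spherical module of $(Q,W)$ over $\KK$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\QQ[[\varepsilon]]$ has uncountable transcendence degree. So we can choose algebraically independent elements in it, one for each cycle of $Q$, whose constant terms are the coefficients of $W'$. Sending the coefficients of $W$ to these elements is an isomorphism of countable subfields. It extends to an isomorphism $\CC\cong\KK$, which gives (1).

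Let $C$ be the set of arrows of $Q'$ outside $F$. The relations $r_c$, $c\in C$, derived from $W$ have coefficients in $\QQ[[\varepsilon]]$ and reduce to $R$. Their differential at $M$ is surjective by \eqref{eq:transversal}. By Hensel's lemma, $M$ lifts to a solution $\widetilde M$ over $K[[\varepsilon]]$. The rank of a matrix over $K[[\varepsilon]]$ is at least that of its reduction. Hence, over $\KK$, the differential at $\widetilde M$ is still surjective and the endomorphisms of $\widetilde M$ are still scalars. So $\widetilde M$ is exceptional, and Lemma~\ref{lem:spherical} gives (2).
\end{proof}

For $m\geq1$, let $\mathcal{Q}(n,m)$ be the finite set of quivers on the vertex set $\{1,\dots,n\}$ without loops or 2-cycles and with at most $m$ arrows between any two vertices. We identify such quivers with their skew-symmetric matrices.

\begin{theorem}\label{thm:generic}
Let $W$ be a generic potential on a quiver $Q$ which contains $Q^u$ as a full subquiver. Then $(Q,W)$ is Galois universal. Thus $\Stab\D(Q,W)$ has infinitely many components, they are permuted faithfully by an action of $\Gal$, and $\Aut\D(Q,W)$ is not generated by $\Aut^\circ\D(Q,W)$ and a finite set.

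For each $m\geq1$, the proportion of quivers in $\mathcal{Q}(n,m)$ to which this applies tends to $1$ as $n\to\infty$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:lift} to $(F^u,R^u)$ and identify $\CC$ with $\KK$. The action of $\Gal$ on $\KK$ fixes the coefficients of $W$. For one $\lambda$ in each Galois orbit choose a lift $\widetilde M_\lambda$ over $\QQ(\lambda)[[\varepsilon]]$, and put $\widetilde M_{\alpha(\lambda)}=\alpha_*\widetilde M_\lambda$. This is well defined, since the stabilizer of $\lambda$ fixes $\QQ(\lambda)[[\varepsilon]]$. The invariant \eqref{eq:tau} of $\widetilde M_\lambda$ is a power series with constant term $\lambda$, so these spherical modules are pairwise non-isomorphic. Hence $(Q,W)$ is Galois universal and Theorem~\ref{thm:universal} applies.

Let $k$ be the number of vertices of $Q^u$, and choose $\lfloor n/k\rfloor$ disjoint ordered sets of $k$ vertices. In a uniformly random element of $\mathcal{Q}(n,m)$, each of them spans a copy of $Q^u$ with probability at least $p=(2m+1)^{-k(k-1)/2}$, because $Q^u$ has no multiple arrows. These events are independent. So the proportion of exceptions is at most $(1-p)^{\lfloor n/k\rfloor}$.
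\end{proof}

For disconnectedness alone a much smaller subquiver suffices, and it leads to Jacobi-finite examples.

\begin{corollary}\label{cor:markov}
If $Q$ contains the Markov quiver as a full subquiver and $W$ is generic, then $\Stab\D(Q,W)$ has infinitely many components. In particular, for every $n\geq3$ there is a connected quiver on $n$ vertices with a non-degenerate Jacobi-finite potential whose stability space has infinitely many components.
\end{corollary}

\begin{proof}
The Markov quiver is associated to the presentation with arrows $a_1,a_2,b_1,b_2$ and relations
\[
b_1a_2=b_2a_1,\qquad b_2a_2=2b_1a_1.
\]
Let $M$ be the representation of dimension $(1,1,1)$ with $a_1=b_1=1$ and $a_2=b_2=\sqrt2$. Its endomorphisms are scalars and its Tits form is $1$. In a first order deformation we may normalize $a_1=b_1=1$, and then $a_2=b_2$ and $a_2^2=2$. So $M$ is exceptional. Let $\widetilde M$ be a lift as in Lemma~\ref{lem:lift}, and take $\alpha\in\Gal$ with $\alpha(\sqrt2)=-\sqrt2$. The ratio $a_2/a_1$ distinguishes $\alpha_*\widetilde M$ from $\widetilde M$, and the first claim follows from Theorem~\ref{thm:criterion}.

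For the second claim, attach a path $3\to4\to\dots\to n$ to the Markov quiver and choose a generic non-degenerate potential $W$. All cycles lie in the Markov quiver, so it suffices to prove Jacobi-finiteness for $n=3$. The dimension of the Jacobian algebra modulo the paths of length at least $l$ is the corank of a matrix whose entries are integral linear forms in the coefficients of the potential. For generic $W$ this corank is minimal. It is therefore bounded, independently of $l$, by the dimension of the Jacobian algebra of the once-punctured torus.
\end{proof}

\end{document}
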